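\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\epsilon}

\begin{document}
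\title{Asymptotically free deformations\\ of conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the continuum limit of two-dimensional conformal field theories (CFTs) deformed by a marginally relevant field. The construction applies to every unitary, modular invariant rational CFT with a non-vanishing one-loop beta function, and uses no free fields. The renormalized correlation functions converge on tori of arbitrary size, are reflection positive, and have infinite-volume limit points. At short distances they approach those of the CFT, multiplied by the powers of a logarithm that the renormalization group predicts. Wess-Zumino-Witten models serve as a running example: here we obtain the current-current deformation for every simple Lie algebra and every level.
\end{abstract}

\tableofcontents

\section{Introduction}

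A quantum field theory is expected to become scale invariant at short distances. This suggests a way of producing new theories: start from a conformal field theory (CFT), add a local field to its action, and remove the cutoff. The most delicate case is that of a \emph{marginally relevant} field. The bare coupling must then vanish logarithmically with the cutoff, divergences occur at every order of perturbation theory, and the limit acquires a scale which the action does not contain. Such theories are called \emph{asymptotically free}. We use this term even when the CFT itself is interacting.

Yang-Mills theory is the best known example. Two dimensions offer a large supply of others, because many CFTs are known there. In particular, every Wess-Zumino-Witten (WZW) model has a marginally relevant current-current interaction. The deformed theory is known as the non-abelian Thirring model or the $\lambda$-deformation~\cite{DF,Kutasov,Sfetsos}.

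It is commonly assumed that every marginally relevant field of a unitary CFT leads to a continuum theory. To our knowledge, this has been proved only for particular deformations of free fields. The methods of constructive field theory rely on Gaussian integrals, and a general CFT does not provide any. In this paper, we show that unitarity and modular invariance can take their place.

\subsubsection*{Prior work}

First, asymptotically free theories have been constructed from free fermions. The Gross-Neveu model was treated by Gaw\c{e}dzki and Kupiainen~\cite{GK} and by Feldman, Magnen, Rivasseau and S\'en\'eor~\cite{FMRS}, and later in~\cite{DR,Duch}. For the free boson, Bhattacharya~\cite{Bh} recently obtained continuum and infinite-volume limits of the marginal sine-Gordon model, together with spectral information that we do not obtain here. These are the results closest to ours.

Second, conformal perturbation theory predicts what a general construction should give. The logarithms that we derive were computed by Cardy~\cite{Cardy} and, for WZW models, by Affleck, Gepner, Schulz and Ziman~\cite{AGSZ}. Li and Vicedo~\cite{LV} study the same flows using effective Hamiltonians. Rigorous convergence results, such as that of Constantinescu and Flume~\cite{CF}, concern relevant fields.

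Third, our starting point is an idea of K\"onig and Scholz~\cite{KS}. They observed that a vertex operator placed between two factors $q^{L_0/2}$ is Hilbert-Schmidt, because its squared norm is a correlation function on a torus. They used this to approximate equispaced insertions along a line by matrix product states. We apply their observation along both cycles of the torus and on all length scales. This controls arbitrary two-dimensional arrangements of fields.

Several other tools are borrowed. The use of reflections in two directions goes back to Nelson's symmetry and the chessboard estimate~\cite{FILS}, and the resulting norm is an analogue of Gowers' box norm~\cite{Gowers}. Randomly shifted grids are used as in~\cite{Arora}. Our polymer expansion follows Brydges and Yau~\cite{BY}, with small polymers collapsed to single sites as in~\cite{ABKM}. The analysis of the marginal flow is in the spirit of~\cite{BBS}.

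\subsection{Deformations of CFTs in 1+1 dimensions}

A CFT is given by its correlation functions, and no action is needed to deform it. For a scalar field $\phi$ of dimension two, one formally inserts $\exp(g\int\phi)$ into every correlation function. We regularize this expression by the product $\prod_x(1+a^2u(x))$ over the sites of a lattice of spacing $a$. Here $u$ consists of $g\phi$ and counterterms.

Suppose that the marginal part of the operator product $\phi(x)\phi(0)$ is $|x|^{-2}\phi$. To leading order, the effective coupling at length $\ell$ then obeys $dg/d\log\ell=\pi g^2$. One therefore expects a continuum limit if the bare coupling behaves like $1/(\pi\log(1/a))$.

\subsection{Results}

\begin{theorem}[Main result, informal version]
Consider a unitary, modular invariant rational CFT whose one-loop beta function does not vanish identically. It has a marginally relevant field, and the following holds for every such field.
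\begin{enumerate}[(i)]
\item The renormalized correlation functions of the deformed theory have a continuum limit on tori of arbitrary size.
\item The limit is reflection positive. It is bounded uniformly in the volume, and thus has infinite-volume limit points.
\item At short distances, and uniformly in the volume, the correlation functions equal those of the CFT times explicit powers of a logarithm.
\end{enumerate}
\end{theorem}

The precise statement is Theorem~\ref{thm:main}. It covers all CFTs with the three properties listed in Definition~\ref{def:cft}, whether rational or not. By (iii), the limit is not the CFT we started from.

We do not verify all of the Osterwalder-Schrader axioms. The correlation functions are constructed on the dense set of points with triadic rational coordinates, and we prove invariance only under the symmetries of the lattices. Full rotation invariance, uniqueness of the infinite-volume limit and the mass gap are left open.

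\subsection*{Outline}
Section~\ref{sec:prelim} fixes the class of CFTs, and Section~\ref{sec:deformed} states the main theorem. Section~\ref{sec:bounded} bounds correlation functions with many insertions. Section~\ref{sec:rg} uses this bound to define an analytic renormalization map, and Section~\ref{sec:limit} removes the cutoffs. Appendix~\ref{app:rational} verifies our assumptions for rational CFTs. Appendix~\ref{app:difference} contains two lemmas on difference equations.

\section{Preliminaries\label{sec:prelim}}

\subsection{Fields and states}

Let $\cF=\bigoplus_{h,\bar h\geq0}\cF_{h,\bar h}$ be a conformal full field algebra~\cite{HK1}, with vertex operators $Y(v,x)$ and two commuting Virasoro actions $L_n,\bar L_n$ of central charge $c$. We assume that it is unitary~\cite{AMT}: it carries an invariant scalar product and an antiunitary PCT involution $\theta$. We also assume that $\cF_{0,0}=\C\one$, that the spins $h-\bar h$ are integers, and that $D=L_0+\bar L_0$ satisfies $\tr e^{-tD}<\infty$ for $t>0$. The eigenspaces of $D$ are denoted $\cF_\Delta$, and $P_\Delta$ is the projection onto $\cF_\Delta$. A field $v$ is \emph{Hermitian} if it has spin zero and $\theta v=v$.

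A \emph{monomial} is a formal commutative product $m=v_1(x_1)\cdots v_n(x_n)$ of fields at distinct points. An \emph{observable} is a linear combination of monomials. The state $\Psi(m)\in\prod_\Delta\cF_\Delta$ is $Y(v_1,x_1)\cdots Y(v_n,x_n)\one$, continued to all configurations. We write $\Psi_y(m)$ for the state of $m$ translated by $-y$, and $\langle m\rangle_\C=\langle\one,\Psi(m)\rangle$.

Similarities act on observables by $v(x)\mapsto(z^{L_0}\bar z^{\bar L_0}v)(zx+y)$. The reflection in the real axis acts antilinearly by $v(x)\mapsto(\theta v)(\bar x)$. Together they define reflections in all lines. The map $\Psi$ is equivariant, with the translation by $y$ acting on states as $E_y=e^{yL_{-1}+\bar y\bar L_{-1}}$. For $r>0$, put
\[
|\psi|_r=\sum_\Delta r^\Delta\|P_\Delta\psi\|\ .
\]
Let $\cU$ be the operator on $\cF$ that implements the change of local coordinate $e^w-1$ in both chiralities, see~\cite[Section 1]{GuiSewing}. It lowers dimensions by non-negative integers.

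\begin{lemma}\label{lem:virasoro}
There are constants $c_0,C>0$ such that $|E_y\psi|_r\leq2|\psi|_{2r}$ whenever $r|y|\leq c_0$, and $\|\cU^{\pm1}v\|\leq e^{C(1+\Delta)}\|v\|$ for $v\in\cF_{\leq\Delta}$.
\end{lemma}
\begin{proof}
The energy bounds of~\cite{GW} give $\|L_nv\|\leq C(1+|n|)^{3/2}(1+\Delta)\|v\|$ on $\cF_{\leq\Delta}$, and likewise for $\bar L_n$. For $v\in\cF_\Delta$, it follows that
\[
|E_yv|_r\leq r^\Delta\sum_k\tbinom{\Delta+k}{k}(C'r|y|)^k\|v\|=r^\Delta(1-C'r|y|)^{-\Delta-1}\|v\|\ .
\]
This proves the first claim. The operators $\cU(t)$ implementing $(e^{tw}-1)/t$ satisfy $\cU(0)=1$ and $\cU'(t)=\cU(t)\sum_{n\geq1}\frac{(-t)^{n-1}}{(n+1)!}(L_n+\bar L_n)$. For $t\leq1$, the sum has norm at most $C(1+\Delta)$ on $\cF_{\leq\Delta}$. Gronwall's inequality gives the second claim.
\end{proof}

\subsection{Transfer operators and the torus}

Consider the cylinder $\C/iq\Z$ with coordinate $z=e^{2\pi x/q}$ and Hamiltonian $H=\frac{2\pi}{q}(D-\frac c{12})$. The \emph{transfer operator} of a monomial in the strip $s<\operatorname{Re}x<t$ is
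\begin{equation}\label{eq:W}
W(m)=e^{-tH}\,Y(\cU_{x_1}v_1,z_1)\cdots Y(\cU_{x_n}v_n,z_n)\,e^{sH}\ .
\end{equation}
The factors are ordered by decreasing real part, and ties are resolved by continuity. The operator $\cU_x$ changes the local coordinate from $x$ to $z$. It is obtained from $\cU$ by composing with dilations and rotations. Up to conventions, \eqref{eq:W} is the product of scaled intertwiners studied in~\cite{KS}.

\begin{definition}\label{def:cft}
In this paper, a \emph{CFT} is an algebra $\cF$ as above with the following properties.
\begin{enumerate}[(C1)]
\item The operators $W(m)$ are Hilbert-Schmidt. They multiply when strips are joined, and $W(m)^*$ is the transfer operator of the mirror image of $m$ in a vertical line. On $T=\C/(p\Z+iq\Z)$, put $\langle m\rangle_T=\tr W(m)$, using a strip of width $p$. These functions are invariant under translations, dilations and the quarter turn (modular invariance).
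\item Suppose that $m$ lies in a disc centered at $y$, and that the concentric disc of twice the radius is embedded and contains no point of $m'$. Then $\langle mm'\rangle_T=\sum_\Delta\langle(P_\Delta\Psi_y(m))(y)\,m'\rangle_T$. The same expansion holds for $\Psi(mm')$.
\item On the square torus of side $2$, with $x_1,\dots,x_4$ the points $(\pm1\pm i)/2$,
\[
|\langle v_1(x_1)\cdots v_4(x_4)\rangle_T|\leq\prod_{i}C^{1+\Delta_i}\|v_i\|\qquad\text{for all }v_i\in\cF_{\Delta_i}\ .
\]
\end{enumerate}
\end{definition}

These properties are a small part of what Segal's axioms demand. The next statement is derived from known results in Appendix~\ref{app:rational}.

\begin{proposition}\label{prop:rational}
Let $V$ be a unitary, rational, $C_2$-cofinite vertex operator algebra of CFT type. Every unitary conformal full field algebra over $V\otimes V$ with $\cF_{0,0}=\C\one$ and modular invariant genus-one correlation functions is a CFT.
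\end{proposition}

The diagonal theories of Huang and Kong are modular invariant~\cite{HK2}. They are unitary if Gui's Hermitian forms on the spaces of intertwiners are positive~\cite[Section 8.3]{GuiUnitary}. By work of Gui and Tener, this holds for all WZW models and unitary minimal models, see~\cite{Tener}. A proof for all such $V$ is given in the recent preprint~\cite{OpenAI}.

\subsection{Marginally relevant fields}

Let $\cS=\bigoplus_{h\leq1}\cF_{h,h}$ be the space of relevant and marginal scalars, including $\one$. Unitarity gives $L_{-1}\cF_{0,1}=\bar L_{-1}\cF_{1,0}=0$. Hence $P_\cS E_y=P_\cS$, so that $P_\cS\Psi_y(m)$ does not depend on $y$.

For $u\in\cF_{1,1}$, let $u_0$ be the mode of $Y(u,x)$ that preserves both $h$ and $\bar h$. Its coefficient in $Y(u,x)$ is $|x|^{-2}$. It is self-adjoint if $u$ is Hermitian. For $u,u'\in\cF_{1,1}$ we have $u_0u'=u_0'u$, by the preceding remark. The \emph{one-loop beta function} is the map $u\mapsto\pi u_0u$ on Hermitian marginal fields.

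\begin{definition}
A Hermitian field $0\neq\phi\in\cF_{1,1}$ is \emph{marginally relevant} if $\phi_0\phi=\phi$.
\end{definition}

Such a field exists unless the one-loop beta function vanishes identically. Indeed, a maximizer of the cubic form $\langle u,u_0u\rangle$ on the unit sphere is an eigenvector of its own zero mode with positive eigenvalue, and can be rescaled. From now on $\phi$ is fixed. We say that $v$ has \emph{exponents} $(\Delta,\kappa)$ if $v\in\cF_\Delta$ and $2\phi_0v=\kappa v$. Such fields span $\cF$, and $\phi$ has exponents $(2,2)$.

\begin{example}[\bf WZW models]\label{ex:wzw}
Let $J^a,\bar J^a$ be the Hermitian currents of the WZW model for a simple Lie algebra $\mathfrak g$ at any level $k\geq1$. Normalize the structure constants by $\sum_{a,b}f^{abc}f^{abd}=2h^\vee\delta^{cd}$, where $h^\vee$ is the dual Coxeter number. Put $\phi=-(2h^\vee)^{-1}\sum_aJ^a_{-1}\bar J^a_{-1}\one$. Then $\phi_0=-(2h^\vee)^{-1}\sum_aJ_0^a\bar J_0^a$, and $\phi_0\phi=\phi$.
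\end{example}

Currents are not necessary. Let $M_p$ be the minimal model with $c=1-6/(p(p+1))$. In $M_{29}\otimes M_5$, the field $\phi_{1,3}\otimes\phi_{3,3}$ has $h=\frac{14}{15}+\frac1{15}=1$ and a non-zero cubic coupling. So this theory has a marginally relevant field as well.

\section{Deformed correlation functions\label{sec:deformed}}

\subsection{Regularization and main statement}

Put $\D=\Z[1/3]$. The tori of the deformed theory are rectangular, with sides in $2\D$. Let $y_1,\dots,y_n$ be distinct points of such a torus $T$ with coordinates in $\D$. For a small power $a$ of $1/3$ and $u\in\cS$, define
\begin{equation}\label{eq:regularized}
\big\langle v_1(y_1)\cdots v_n(y_n)\big\rangle_T^{a,u}=\Big\langle\prod_iv_i(y_i)\prod_{\substack{x\in a\Z^2\cap T\\x\neq y_1,\dots,y_n}}\big(1+a^2u(x)\big)\Big\rangle_T\ .
\end{equation}
This is a finite sum of CFT correlation functions.

\begin{theorem}\label{thm:main}
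Let $\phi$ be a marginally relevant field of a CFT. There are powers $\eps^{-1},\lambda>1$ of $3$, Hermitian fields $u_N\in\cS$, and linear maps $v\mapsto[v]_N$ preserving each $\cF_{\leq\Delta}$, such that the following holds with $a_N=\eps\lambda^{-N}$.
\begin{enumerate}[(i)]
\item \emph{Bare coupling.} As $N\to\infty$, we have $a_N^{2-D}u_N=(\phi+o(1))/(\pi\log(1/a_N))$.
\item \emph{Continuum limit.} For all $T$, $n\geq0$, $v_i$ and $y_i$, the limit
\[
G_T\big(v_1(y_1)\cdots v_n(y_n)\big)=\lim_{N\to\infty}\big\langle[v_1]_N(y_1)\cdots[v_n]_N(y_n)\big\rangle_T^{a_N,u_N}
\]
exists, and $G_T(1)>0$. It is invariant under translations by $\D^2$ and covariant under the quarter turn. It is reflection positive with respect to all horizontal and vertical lines with coordinate in $\frac12+\D$.
\item \emph{Infinite volume.} For each monomial $m$, the quotient $S_T(m)=G_T(m)/G_T(1)$ is bounded uniformly over large tori with even integer sides. Along a subsequence of squares, $S_T$ therefore converges to a functional $S_\infty$ on the plane with the same invariance and positivity properties.
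\item \emph{Short distances.} Let $v_i$ have exponents $(\Delta_i,\kappa_i)$. As $\ell=\lambda^{-k}\to0$,
\[
\prod_i\ell^{\Delta_i}\Big(\log\frac1\ell\Big)^{\kappa_i}\,S_T\big(v_1(\ell y_1)\cdots v_n(\ell y_n)\big)\longrightarrow\big\langle v_1(y_1)\cdots v_n(y_n)\big\rangle_\C\ ,
\]
uniformly over tori with even integer sides. The same limit holds for $S_\infty$.
\end{enumerate}
\end{theorem}

In particular, $S_\infty(\phi(\ell)\phi(0))\sim\|\phi\|^2\ell^{-4}(\log(1/\ell))^{-4}$. No field of a CFT with discrete spectrum has such a two-point function.

\subsection{Proof strategy}

We expand~\eqref{eq:regularized} as a gas of clusters of insertions, called polymers. A renormalization step shrinks the torus and merges nearby polymers. Any isolated small polymer is replaced by its operator product expansion. No integration is performed, so the step is an exact identity.

The main difficulty is to bound a correlation function with many insertions, on many scales, by a product of local factors. We obtain such a bound by cutting the torus into rectangles and using Hilbert-Schmidt norms in both directions. The renormalization step then becomes an analytic map on a Banach space, and its derivative contracts all but finitely many directions. It remains to find a trajectory that leaves the origin along $\phi$, and to approximate it by lattice theories.

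\section{Bounded insertions\label{sec:bounded}}

In Sections~\ref{sec:bounded}--\ref{sec:limit}, distances are taken in the maximum norm, while $|x|$ remains the complex modulus. Rectangles have sides parallel to the axes.

\subsection{The box norm}

Let $F$ be an observable in an open rectangle $R$ of size $p\times q$. Let $\theta_1$ and $\theta_2$ be the reflections in the right and upper sides of $R$. By (C1),
\[
\|F\|_R^4:=\langle F\cdot\theta_1F\cdot\theta_2F\cdot\theta_1\theta_2F\rangle_{2p\times2q}=\|W(F\cdot\theta_2F)\|_\HS^2\geq0\ .
\]
We call $\|F\|_R$ the \emph{box norm}. It is invariant under translations, dilations, reflections in the axes and the quarter turn.

\begin{lemma}\label{lem:box}
Let $F_R$ denote an observable in the rectangle $R$.
\begin{enumerate}[(i)]
\item If a line cuts $R$ into rectangles $R_1$ and $R_2$, then $\|F_{R_1}F_{R_2}\|_R\leq\|F_{R_1}\|_{R_1}\|F_{R_2}\|_{R_2}$.
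\item If a strip of a cylinder is cut into a grid of rectangles with at least two rows, then $\|W(\prod_RF_R)\|_\HS\leq\prod_R\|F_R\|_R$.
\item If a torus is cut into a grid with at least two rows and two columns, then $|\langle\prod_RF_R\rangle_T|\leq\prod_R\|F_R\|_R$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a vertical cut, (i) is the submultiplicativity of the Hilbert-Schmidt norm. A quarter turn reduces a horizontal cut to a vertical one.

By (i), it suffices to prove (ii) for two rectangles, one above the other, containing $F_1$ and $F_2$. Then $\|W(F_1F_2)\|_\HS^2=\langle F_1F_2\cdot\theta_1F_1\cdot\theta_1F_2\rangle$. Evaluate this with the transfer operators $W'$ in the vertical direction. The result is
\[
\tr W'(F_1\cdot\theta_1F_1)\,W'(F_2\cdot\theta_1F_2)\leq\|F_1\|_{R_1}^2\|F_2\|_{R_2}^2\ ,
\]
by the Cauchy-Schwarz inequality. For (iii), split the torus into two strips and apply Cauchy-Schwarz and (ii).
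\end{proof}

\subsection{Insertions on many scales}

Consider a non-empty monomial $m=\prod_iv_i(x_i)$ with $v_i\in\cF_{\Delta_i}$, and assign a \emph{depth} $k_i\in\{0,1,2,\dots\}$ to each point. We call $m$ \emph{admissible} if each $x_i$ has distance at least $3^{-k_i}$ from all other points. Let $n_k$ be the least number of closed squares of side $3^{-k}$ that cover the points of depth at least $k$. Put $\nu(m)=\sum_kn_k$, and define the weight
\begin{equation}\label{eq:weight}
w(m)=C_0^{\nu(m)}\prod_i(C_03^{k_i})^{\Delta_i}\|v_i\|\ .
\end{equation}
Since $\nu$ is subadditive, $w$ is submultiplicative. A closed square of side $3^{-k}$ contains at most four points of depth $k$. So an admissible monomial has at most $4\nu(m)$ points.

\begin{theorem}\label{thm:bound}
There is a constant $C_0\geq1$ such that every admissible monomial satisfies
\begin{enumerate}[(i)]
\item $|\langle m\rangle_T|\leq C_0^{\operatorname{area}(T)}w(m)$, if the sides of $T$ are integers $\geq2$;
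\item $|\Psi(m)|_{1/C_0}\leq w(m)$, if $m$ lies in $[-1,1]^2$.
\end{enumerate}
\end{theorem}

This plays the role that determinant bounds play for fermions. The essential point is that no factorial of the number of insertions appears.

\begin{proof}
(i) Translate the unit grid by a uniformly distributed vector, and consider its triadic refinements. Almost surely no $x_i$ lies on a grid line. Squares of side $3^{-l}$ are said to have level $l$. Let $l_i$ be the least $l\geq k_i$ such that $x_i$ lies in the central ninth of its square of level $l$. These events are independent in $l$ and have probability $1/9$, so $l_i-k_i$ has mean $8$. We may thus fix a translation with
\begin{equation}\label{eq:shift}
\sum_i(1+\Delta_i)(l_i-k_i)\leq8\sum_i(1+\Delta_i)\ .
\end{equation}
Cut the torus into unit squares. Then cut into nine pieces every square of level $l$ that contains some $x_i$ with $l<l_i$. By admissibility, $x_i$ ends up alone in its square of level $l_i$. At most $4n_l$ squares of level $l$ contain a point of depth at least $l$. Hence at most $4\nu(m)+\sum_i(l_i-k_i)$ squares are subdivided.

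Four more cuts isolate the square of side $3^{-l_i-1}$ centered at $x_i$. They leave four empty rectangles whose aspect ratios lie in a fixed compact subset of $(0,\infty)$. All empty rectangles therefore have box norm at most $C$. By (C3) and dilation invariance, the square around $x_i$ has box norm at most $C^{1+\Delta_i}3^{l_i\Delta_i}\|v_i\|$. We multiply these bounds using Lemma~\ref{lem:box}. By~\eqref{eq:shift} and the bound on the number of points, this gives (i) for large $C_0$.

The same argument applies on the cylinder with $q=2$, for a monomial in $0<\operatorname{Re}x<1$. It shows that $\|W(m)\|_\HS\leq w(m)$, where the strip consists of the two columns of the grid that cover this region.

(ii) Let $m^+$ be the translate of $m$ by $3$. The map $z\mapsto\pi^{-1}\log z$ embeds $3+[-1,1]^2$ into that region of the cylinder and is bi-Lipschitz. Transport $m^+$ by this map, replacing each $v_i$ by $\cU_{x_i}^{-1}v_i$. By Lemma~\ref{lem:virasoro}, the result is a sum of at most $\prod_i(1+\Delta_i)$ monomials. Their fields are homogeneous, of dimension at most $\Delta_i$ and norm at most $C^{1+\Delta_i}\|v_i\|$. They become admissible when all depths are raised by a fixed amount, and then have $\nu\leq C\nu(m)$.

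Apply~\eqref{eq:W} to the vacuum and use the cylinder estimate for each of these monomials. This gives $\|P_\Delta\Psi(m^+)\|\leq C^\Delta w(m)$, after increasing $C_0$. We can sum over $\Delta$ because $\tr e^{-D}<\infty$. Finally, $\Psi(m)=E_{-3}\Psi(m^+)$, so Lemma~\ref{lem:virasoro} gives (ii) after a last increase of $C_0$.
\end{proof}

\section{The renormalization map\label{sec:rg}}

We use three parameters, chosen in this order. First, $\eps=3^{-\mu}\leq1/9$ is fixed so that $\eps C_0\leq c_0$. Second, $\lambda=3^s$ is large, with $\eps\lambda\geq200$. Third, $A$ is large depending on $\lambda$.

\subsection{Polymers and activities}

Let $\Gamma$ be the lattice $\eps\Z^2$, in the plane or on a large torus with integer sides. A finite subset of $\Gamma$ is \emph{connected} if it is so when points at distance at most $3$ are joined.

A \emph{polymer} is a pair $(X,m)$. Its \emph{shape} $X$ is a non-empty connected set. The monomial $m$ is admissible, and its points lie in $\D^2$ within distance $1$ of $X$. A polymer is \emph{small} if $|X|\leq16$, and \emph{large} otherwise. Polymers are \emph{compatible} if their shapes have distance greater than $3$. The product of the monomials of compatible polymers is admissible.

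The \emph{type} $\tau$ of a polymer records $X$ and the positions, depths and dimensions of the fields. An \emph{activity} $K$ assigns to each type a tensor $K_\tau\in\cF_{\Delta_1}\otimes\cdots\otimes\cF_{\Delta_n}$, viewed as a linear combination of polymers. We extend $w$ to tensors by using the projective tensor norm in~\eqref{eq:weight}. Bounds for monomials then carry over. Activities of finite norm
\[
\|K\|=\sup_{y\in\Gamma}\ \sum_{\tau:\,X\ni y}A^{|X|}w(K_\tau)
\]
form a Banach space. On a torus, put
\[
Z_T(K)=\sum_{\{\tau_1,\dots,\tau_n\}\text{ compatible}}\langle K_{\tau_1}\cdots K_{\tau_n}\rangle_T\ .
\]
By Theorem~\ref{thm:bound}(i), the sum of the absolute values is at most $C_0^{\operatorname{area}(T)}e^{|\Gamma|\|K\|}$. So $Z_T$ is an entire function of $K$.

Let $\delta_t$ be the dilation by $3^{-t}$, combined with raising all depths by $t$. It preserves admissibility. For $x\in\Gamma$, let $[x]$ be the lattice point nearest to $x/\lambda$. It is unique because $\lambda$ is odd.

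\begin{lemma}\label{lem:geometry}
There are a constant $C_1$, independent of $\lambda$ and $A$, and a constant $C_\lambda\geq1$, independent of $A$, such that every polymer satisfies
\begin{enumerate}[(i)]
\item $w(\delta_sm)\leq C_\lambda^{|X|}w(m)$;
\item $|\Psi_x(m)|_{1/(C_1|X|)}\leq C_1^{|X|}w(m)$ for $x\in X$, in the plane;
\item $|[X]|\leq|X|/2$, if it is large.
\end{enumerate}
\end{lemma}
\begin{proof}
A walk around a spanning tree of $X$ has length at most $6|X|$. So $X$ is covered by $1+6|X|/r$ squares of side $r$. Taking $r=\eps\lambda/2$ gives $|[X]|\leq4+|X|/4$, which implies (iii). Taking $r=3,\dots,3^t$ gives $\nu(\delta_tm)\leq\nu(m)+4t+12|X|$. The other factors in~\eqref{eq:weight} are invariant under $\delta_t$, and (i) follows. For (ii), choose $t$ with $3|X|\leq3^t<9|X|$ and apply Theorem~\ref{thm:bound}(ii) to $\delta_tm$, centered at the image of $x$.
\end{proof}

We require $\lambda\geq32C_0C_1$ and $A\geq\max\{4C_1,(eC_\lambda)^2\}$.

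\subsection{Definition and analyticity}

Give each polymer a \emph{root} $x\in X$, chosen with weight $1/|X|$. Its \emph{new shape} is $\{[x]\}$ if it is small, and $[X]$ if it is large. New shapes are connected, and
\begin{equation}\label{eq:near}
\text{all points of $X$ and $m$, divided by $\lambda$, lie within $\eps$ of the new shape.}
\end{equation}
A \emph{cluster} is a set of compatible rooted polymers whose new shapes have a connected union $X'$. Its image is the polymer $(X',\delta_s\prod m)$, with one exception. A cluster consisting of a single small polymer is mapped to the state
\[
\Psi_{[x]}(\delta_sm)=E_{x/\lambda-[x]}\,\lambda^{-D}\,\Psi_x(m)\ ,
\]
inserted at $[x]$ with depth $0$ and shape $\{[x]\}$. We define $\cR(K)$ as the sum of the images of all clusters formed from $K$. Let $\cR_n$ be the symmetric $n$-linear part of $\cR$, which comes from clusters of $n$ polymers. Write $\cL=\cR_1$ and $Q=\cR_2$.

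\begin{proposition}\label{prop:map}
The following holds in the plane and on all large tori $T$ for which $T/\lambda$ has integer sides, with uniform constants.
\begin{enumerate}[(i)]
\item $\|\cR_n\|\leq C^n$. In particular, $\cR$ is analytic near $0$.
\item For $R\geq16$, the restriction of $\cL$ to polymers with $|X|>R$ has norm at most $\lambda^2(C_\lambda A^{-1/2})^R\leq\lambda^22^{-R}$.
\item $Z_T(K)=Z_{T/\lambda}(\cR(K))$ for small $\|K\|$.
\end{enumerate}
\end{proposition}
\begin{proof}
There are $\lambda^2$ sites $x$ with a given value of $[x]$. So (ii) follows from parts (i) and (iii) of Lemma~\ref{lem:geometry}. By Lemma~\ref{lem:virasoro} and the choice of $\eps$, a state $E_{x/\lambda-[x]}\lambda^{-D}\psi$ inserted with depth $0$ has total weight
\begin{equation}\label{eq:collapse}
C_0\big|E_{x/\lambda-[x]}\lambda^{-D}\psi\big|_{C_0}\leq2C_0|\psi|_{2C_0/\lambda}\ .
\end{equation}
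Together with Lemma~\ref{lem:geometry}(ii), this shows that $\cL$ is bounded.

Let $n\geq2$. The image of a cluster has $A^{|X'|}w\leq\prod_iC\,A^{|X_i|}e^{-|X_i|}w(m_i)$. For large polymers this uses $A\geq(eC_\lambda)^2$, and for small ones the loss is absorbed in $C$. Join two polymers if their new shapes have distance at most $3$. A polymer joined to one of shape $X$ contains one of $C|X|$ specified sites. Sum over labeled spanning trees of this graph, starting from the leaves. A vertex with $d$ children costs $(C|X|)^de^{-|X|}\leq C^dd!$. The sum of $\prod d!$ over rooted labeled trees on $n$ vertices is at most $4^nn!$. Dividing by the $n!$ labelings gives (i).

For (iii), decompose a compatible family of rooted polymers into maximal clusters. Their images are compatible. Conversely, by~\eqref{eq:near}, clusters with compatible images consist of compatible polymers. The sum thus factorizes over the images. The correlation functions are unchanged by the dilation. By (C2) and~\eqref{eq:near}, they are also unchanged when an isolated small polymer is replaced by its state. Theorem~\ref{thm:bound}(i) and~\eqref{eq:collapse} give absolute convergence after each replacement.
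\end{proof}

\subsection{The linear part}

We need two closed subspaces of activities in the plane. The space $\cB$ consists of those that are invariant under $\Gamma$ and the quarter turn. The space $\cB^\bullet$ consists of those supported on shapes that contain $0$, and it will describe an inserted field. The map $\cR$ preserves $\cB$. Its derivative $\cR'(K)$ preserves $\cB^\bullet$, because the new shape of a polymer with $0\in X$ again contains $0$. Define
\begin{align*}
\gamma(K)&=\eps^{-2}\sum_{\tau:\,X\ni0}|X|^{-1}P_\cS\Psi(K_\tau)&&\text{for }K\in\cB\ ,\\
\gamma^\bullet_\Delta(J)&=\sum_\tau P_{\leq\Delta}\Psi(J_\tau)&&\text{for }J\in\cB^\bullet\ .
\end{align*}
Both maps are bounded, by Lemma~\ref{lem:geometry}(ii). The first is the sum of $P_\cS\Psi$ over all polymers, per unit area. Hence
\begin{equation}\label{eq:intertwine}
\gamma\cL=\lambda^{2-D}\gamma\ ,\qquad\gamma^\bullet_\Delta\cL=\lambda^{-D}\gamma^\bullet_\Delta\ .
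\end{equation}

\begin{proposition}\label{prop:linear}
For suitable $\lambda$ and $A$, the operator $\cL$ has norm at most $1/2$ on $\ker\gamma$. For every $\Delta$, its spectral radius on $\ker\gamma_\Delta^\bullet$ is less than $\lambda^{-\Delta}$.
\end{proposition}
\begin{proof}
Let $\gamma(K)=0$ and $\|K\|\leq1$. In this paragraph, $C$ is independent of $\lambda$ and $A$. Put $\psi=\sum|X|^{-1}\Psi(K_\tau)$, where the sum runs over small types with $0\in X$. Then $|\psi|_{1/(16C_1)}\leq C_1/A$. The vector $\psi$ is invariant under the quarter turn, and spins of fields with $\Delta\leq2$ are at most $2$. So $P_{\leq2}\psi=P_\cS\psi$. This vector cancels the contribution of the large polymers to $\gamma(K)$, and thus has norm at most $CA^{-17}$. Let $\Delta_*$ be the smallest dimension greater than $2$. By~\eqref{eq:collapse} and Proposition~\ref{prop:map}(ii),
\[
\|\cL K\|\leq C\lambda^{2-\Delta_*}+C\lambda^2A^{-16}+\lambda^2(C_\lambda A^{-1/2})^{16}\ .
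\]
This is at most $1/2$ if first $\lambda$ and then $A$ are large. Both are fixed from now on.

Let $\gamma^\bullet_\Delta(J)=0$ and $\|J\|\leq1$, and let $\Delta'$ be the smallest dimension greater than $\Delta$. Split $J=J'+J''$, where $J'$ contains the polymers with $|X|\leq rn$. Proposition~\ref{prop:map}(ii) and Lemma~\ref{lem:geometry}(ii) give
\[
\|\cL^nJ''\|\leq\|\cL\|^{n-1}\lambda^22^{-rn}\ ,\qquad\|\gamma_\Delta^\bullet(J')\|=\|\gamma^\bullet_\Delta(J'')\|\leq C2^{-rn}\ .
\]
For a large constant $r$, both are $O(\lambda^{-n\Delta'})$. Each step at least halves a large shape. So for large $n$, the activity $\cL^nJ'$ is the state $\lambda^{-nD}\Psi(J')$ inserted at $0$. Its components of dimension at most $\Delta$ were just bounded. By Lemma~\ref{lem:geometry}(ii), the others have norm $O((n\lambda^{-n})^{\Delta'})$. The spectral radius is thus at most $\lambda^{-\Delta'}$.
\end{proof}

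By~\eqref{eq:intertwine}, the remaining eigenvalues of $\cL$ on $\cB$ are at least $1$. So $\ker\gamma$ has an invariant complement $\{e_u:u\in\cS\}$, with $\gamma(e_u)=u$. On $\cB^\bullet$, an invariant complement of $\ker\gamma_\Delta^\bullet$ is $\{e_v^\bullet:v\in\cF_{\leq\Delta}\}$, where $e_v^\bullet$ is $v(0)$ with depth $0$ and shape $\{0\}$.

\subsection{The lattice theory and the quadratic part}

Expand $\prod_{x\in\Gamma}(1+\eps^2u(x))$ as a sum over sets of sites, and decompose each set into connected components. This writes its expectation as $Z_T(\cI(u))$. The activity $\cI(u)$ assigns to a shape $X$ the observable $\prod_{x\in X}\eps^2u(x)$, with all depths equal to $\mu$. If a term $\eta\,v(0)$ is added to the factor at $0$, the activity becomes $\cI(u)+\eta\,\cI^\bullet(u)v$.

At most $C^n$ shapes of size $n$ contain a given site. So $\cI(u)\in\cB$ and $\cI^\bullet(u)v\in\cB^\bullet$ are analytic near $u=0$, and
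\begin{equation}\label{eq:initial}
\gamma\,\cI(u)=u+O(\|u\|^2)\ ,\qquad\gamma_\Delta^\bullet\,\cI^\bullet(u)=1+O(\|u\|)\quad\text{on }\cF_{\leq\Delta}\ .
\end{equation}

\begin{proposition}\label{prop:oneloop}
Put $b=\pi\log\lambda$. For $u,u'\in\cF_{1,1}$ and $v\in\cF_\Delta$, we have
\[
P_2\,\gamma\,Q(e_u,e_{u'})=b\,u_0u'\ ,\qquad\lambda^\Delta P_\Delta\,\gamma_\Delta^\bullet\,Q(e_u,e_v^\bullet)=b\,u_0v\ .
\]
\end{proposition}
\begin{proof}
Expand $\cR^n(\cI(tu))=tK_{n,1}+t^2K_{n,2}+\cdots$. Then $K_{n,1}=e_u+O(2^{-n})$ and $K_{n+1,2}=\cL K_{n,2}+Q(K_{n,1},K_{n,1})$. By~\eqref{eq:intertwine},
\[
P_2\gamma K_{n,2}=n\,P_2\gamma\,Q(e_u,e_u)+O(1)\ .
\]
On the other hand, $K_{n,2}$ comes from the pairs of sites that have merged into one polymer within $n$ steps. By (C2), the steps only dilate the state of such a pair. Hence
\[
P_2\gamma K_{n,2}=\frac{\eps^2}2\sum_{x\in\Gamma\setminus0}\chi_n(x)\,|x|^{-2}\,u_0u\ ,
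\]
where $\chi_n(x)\in[0,1]$ is the fraction of merged pairs among those with separation $x$. By~\eqref{eq:near}, $\chi_n=1$ at distances below $2\lambda^n$ and $\chi_n=0$ at distances above $4\lambda^n$. The right side is therefore $nb\,u_0u+O(1)$. Comparison and polarization give the first formula.

For the second, take the coefficient of $t$ in $\lambda^{n\Delta}P_\Delta\gamma_\Delta^\bullet(\cR^n)'(\cI(tu))\,\cI^\bullet(tu)v$. The recursion gives $2n\lambda^\Delta P_\Delta\gamma_\Delta^\bullet Q(e_u,e_v^\bullet)+O(1)$. The direct calculation gives $\eps^2\sum_{x\neq0}\chi_n(x)P_\Delta Y(u,x)v$, with a cutoff $\chi_n$ of the same kind. Now $|x|^2P_\Delta Y(u,x)v$ is a trigonometric polynomial in $\arg x$ with mean $u_0v$. Comparing the sum with an integral gives $2nb\,u_0v+O(1)$.
\end{proof}

\section{The continuum limit\label{sec:limit}}

The index $j$ now labels the length scale $\lambda^{-j}$, so that $\cR$ lowers $j$ by one. For a field with exponents $(\Delta,\kappa)$, put $\omega_j=\lambda^{j\Delta}(j\log\lambda)^{-\kappa}$.

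\subsection{The asymptotically free trajectory}

\begin{proposition}\label{prop:trajectory}
There are $\alpha>1$ and activities $K_j\in\cB$, defined for large $j$, with
\[
K_{j-1}=\cR(K_j)\ ,\qquad K_j=\frac{e_\phi}{bj}+O(j^{-\alpha})\ .
\]
For every $v$ with exponents $(\Delta,\kappa)$, there are $J_j\in\cB^\bullet$, defined for large $j$, with $J_{j-1}=\cR'(K_j)J_j$ and $J_j/\omega_j\to e_v^\bullet$.
\end{proposition}
\begin{proof}
We use Lemma~\ref{lem:slow} and its notation, with $\cE=\cB$ and $\cE_c=\{e_u:u\in\cF_{1,1}\}$. Put $M=2b^{-1}Q(e_\phi,\cdot)$. By Proposition~\ref{prop:oneloop}, $M_c=2\phi_0$, which is self-adjoint. Choose $\alpha\in(1,3/2)$ outside its spectrum. With $K_j=e_\phi/(bj)+x_j$, the recursion reads $x_{j-1}=(\cL+M/j)x_j+f_j(x_j)$, where
\[
f_j(x_j)=\Big(\frac{Q(e_\phi,e_\phi)}{b^2j^2}-\frac{e_\phi}{bj(j-1)}\Big)+Q(x_j,x_j)+\sum_{n\geq3}\cR_n(K_j,\dots,K_j)\ .
\]
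The bracket is $O(j^{-2})$. Its component in $\cE_c$ is $O(j^{-3})$, because $\phi_0\phi=\phi$. Regard $f$ as a map from the unit ball of $\|\cdot\|_\alpha$ to $\|\cdot\|'_\alpha$. It has size $O(j_0^{\alpha-3/2}+j_0^{1-\alpha})$ and Lipschitz constant $O(j_0^{1-\alpha})$. For large $j_0$, Lemma~\ref{lem:slow} and the contraction principle give $x$.

Next take $\cE=\cB^\bullet$, the operator $\lambda^\Delta\cL$, and $\cE_c=\{e_{v'}^\bullet:v'\in\cF_\Delta\}$. We have $\lambda^\Delta\cR'(K_j)=\lambda^\Delta\cL+M/j+O(j^{-\alpha})$, where again $M_c=2\phi_0$. Look for a solution of the form $\lambda^{j\Delta}(j^{-\kappa}e_v^\bullet+x_j)$. The inhomogeneous term in the recursion for $x_j$ is $O(j^{-\kappa-1})$. Its component in $\cE_c$ is $O(j^{-\kappa-\alpha})$, because $2\phi_0v=\kappa v$. Choose $\sigma\in(0,\alpha-1)$ with $\kappa+\sigma$ outside the spectrum of $M_c$, and apply Lemma~\ref{lem:slow} with exponent $\kappa+\sigma$. The term $O(j^{-\alpha})x_j$ is a perturbation of norm $O(j_0^{1-\alpha})$. We obtain $x_j=O(j^{-\kappa-\sigma})$, and it remains to multiply by $(\log\lambda)^{-\kappa}$.
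\end{proof}

\subsection{Bare couplings and bare fields}

Given $\hat u_N\in\cS$ and $\hat v_N\in\cF_{\leq\Delta}$, let $K_j^N$ and $J_j^N$, $j\leq N$, solve the two recursions with $K_N^N=\cI(\hat u_N)$ and $J_N^N=\cI^\bullet(\hat u_N)\hat v_N$.

\begin{proposition}\label{prop:bare}
There are $\hat u_N=(\phi+o(1))/(bN)$ and $j_0$ such that
\[
\|K_j^N-K_j\|\leq CN^{-1}(3/4)^{N-j}\qquad\text{for }j_0\leq j\leq N\ .
\]
For each $v$ with exponents $(\Delta,\kappa)$, there are $\hat v_N=O(\omega_N)$, $\vartheta<1$ and $j_v$ such that $\|J_j^N-J_j\|\leq C\omega_j\vartheta^{N-j}$ for $j_v\leq j\leq N$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:shadow} to $d_j=K_j^N-K_j$, with $\cE_1=\{e_u:u\in\cS\}$, $\cE_2=\ker\gamma$ and $\vartheta=3/4$. The maps $r_j(d)=\cR(K_j+d)-\cR(K_j)-\cL d$ vanish at $0$. They have Lipschitz constant $O(1/j)$ for $d=O(1/N)$. By~\eqref{eq:initial}, the image of $\cI$ is locally the graph of a Lipschitz map $\cE_1\to\cE_2$. Its translate by $-K_N$ is the graph of a map $h$ with $h(0)=O(1/N)$. The lemma gives $\hat u_N$ and the first estimate. Formula~\eqref{eq:shadow1} then gives
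\[
\|\gamma(d_N)\|\leq C\sum_{i\leq N}i^{-1}N^{-1}(3/4)^{N-i}=O(N^{-2})\ .
\]
With~\eqref{eq:initial}, this yields $\hat u_N=\gamma(K_N)+O(N^{-2})$.

For the fields, apply the lemma to $d_j=(J_j^N-J_j)/\omega_j$ and the operator $\lambda^\Delta\cL$. Take $\cE_1=\{e_{v'}^\bullet:v'\in\cF_{\leq\Delta}\}$ and $\cE_2=\ker\gamma_\Delta^\bullet$, and choose $\vartheta\in(3/4,1)$ above the spectral radius on $\cE_2$. The maps $r_j$ are now affine. Their linear part is $O(1/j)$, and $r_j(0)=O((3/4)^{N-j})$ by the first estimate. By~\eqref{eq:initial}, the initial condition is again a graph, with $h(0)=O(1)$.
\end{proof}

We set $u_N=\lambda^{N(2-D)}\hat u_N$ and $[v]_N=\lambda^{-ND}\hat v_N$. This proves Theorem~\ref{thm:main}(i).

All objects above are unique fixed points of contractions. These contractions are built from maps that commute with the quarter turn and with the reflection $\theta$. So $u_N$ is Hermitian. Likewise, $v\mapsto[v]_N$ is linear on each joint eigenspace of $D$ and $\phi_0$, and it commutes with both symmetries. We extend it linearly to $\cF$.

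\subsection{Correlation functions on tori}

\begin{proposition}\label{prop:torus}
The limits $G_T$ exist. Let $v_i$ have exponents $(\Delta_i,\kappa_i)$ and scale factors $\omega_{i,j}$. Then, for $\ell=\lambda^{-k}$ and $k\to\infty$,
\begin{equation}\label{eq:smalltorus}
\prod_i\omega_{i,k}^{-1}\;G_{\ell T}\Big(\prod_iv_i(\ell y_i)\Big)\longrightarrow\Big\langle\prod_iv_i(y_i)\Big\rangle_T\ .
\end{equation}
\end{proposition}
\begin{proof}
Introduce commuting variables $\eta_1,\dots,\eta_n$ with $\eta_i^2=0$. On the torus $\lambda^NT$, take the product $\prod_x(1+\eps^2\hat u_N(x))$ and add $\eta_i\hat v_{i,N}$ to the factor at $\lambda^Ny_i$. Let $\bK_N^N$ be the corresponding activity, and put $\bK_{j-1}^N=\cR(\bK_j^N)$. By dilation invariance and Proposition~\ref{prop:map}(iii), the regularized correlation function is the coefficient of $\eta_1\cdots\eta_n$ in $Z_{\lambda^jT}(\bK_j^N)$. This holds for all $j$ for which the bounds below are established.

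For $\bK=\sum_I\eta^IK_I$, where $I\subset\{1,\dots,n\}$, put
\[
\|\bK\|_j=\sum_I\|K_I\|\prod_{i\in I}\frac{\delta}{\omega_{i,j}}\ .
\]
The bounds of Proposition~\ref{prop:map} hold in this norm, and $\|\cdot\|_{j-1}\leq C\|\cdot\|_j$. Let $\Pi$ be the restriction to shapes with $|X|>R$. Such shapes arise under $\cL$ only from shapes with $|X|>R$. By Proposition~\ref{prop:map}(i) and (ii), we can thus fix a large $R$ and a small $\rho$ such that
\begin{equation}\label{eq:largecontract}
\|\Pi\cR(\bK)-\Pi\cR(\bK')\|_{j-1}\leq\tfrac14\|\bK-\bK'\|_j\qquad\text{if }\|\bK\|_j,\|\bK'\|_j\leq\rho\ .
\end{equation}

Choose $j_1$ such that, for $j\geq j_1$, the sides of $\lambda^jT$ are integers and the $\lambda^jy_i$ are lattice points. We also require that the sides and the mutual distances of these points exceed $10R$. By~\eqref{eq:near}, the value of $\bK_j^N$ on a shape depends only on the initial data within distance $1$ of that shape, in the units of level $j$. For $|X|\leq R$, this neighborhood lifts to the plane and contains at most one $\lambda^jy_i$. Therefore
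\begin{equation}\label{eq:local}
(1-\Pi)\bK_j^N=(1-\Pi)\Big(K_j^N+\sum_i\eta_iJ_{i,j}^N\Big)\ ,
\end{equation}
where $J_{i,j}^N$ is translated to $\lambda^jy_i$.

Take $\delta$ small and $j_1$ large. By Propositions~\ref{prop:trajectory} and~\ref{prop:bare}, the right side of~\eqref{eq:local} then has norm at most $\rho/2$, and $\|\bK_N^N\|_N\leq\rho$. Induction using~\eqref{eq:largecontract} gives $\|\bK_j^N\|_j\leq\rho$ for $j_1\leq j\leq N$.

Consider two trajectories that stay in these balls on the levels $j,\dots,j+r$. Iterating~\eqref{eq:largecontract} gives
\begin{equation}\label{eq:stability}
\|\bK_j-\bK_j'\|_j\leq\sum_{l=0}^{r-1}4^{-l}\big\|(1-\Pi)(\bK_{j+l}-\bK_{j+l}')\big\|_{j+l}+2\rho\,4^{-r}\ .
\end{equation}
The activities~\eqref{eq:local} converge as $N\to\infty$, by Proposition~\ref{prop:bare}. Since $r$ is arbitrary, $\bK_j^N$ is a Cauchy sequence for each $j\geq j_1$. As $Z_{\lambda^jT}$ is continuous, $G_T$ exists.

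Now start from $\ell T$ and the points $\ell y_i$. The level $j+k$ lives on $\lambda^jT$, and the constants $R,\rho,\delta,j_1$ can be kept. Let $N\to\infty$, and replace $\eta_i$ by $\eta_i/\omega_{i,k}$. As $k\to\infty$, the weights in the norm tend to $\delta\lambda^{-j\Delta_i}$. By Proposition~\ref{prop:trajectory}, the part~\eqref{eq:local} tends to
\[
\bK_j'=\sum_i\eta_i\lambda^{j\Delta_i}e_{v_i}^\bullet\ ,
\]
with the $i$-th term translated to $\lambda^jy_i$. This is itself a trajectory, since its polymers are isolated single sites. By~\eqref{eq:stability}, the full activity tends to $\bK_j'$. The coefficient of $\eta_1\cdots\eta_n$ in $Z_{\lambda^jT}(\bK_j')$ is the right side of~\eqref{eq:smalltorus}.
\end{proof}

\subsection{Reflection positivity and infinite volume}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The invariance properties in (ii) hold for~\eqref{eq:regularized} and pass to the limit. Since $1/a_N$ is odd, a line with coordinate in $\frac12+\D$ runs midway between lattice lines for large $N$. So does the opposite line on the torus. As $u_N$ is Hermitian, the reflection exchanges the interactions in the two halves. The regularized expectation of an observable times its mirror image is thus of the form $\tr W^*W\geq0$. This proves reflection positivity.

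\emph{Lower bound.} Let $\ell$ be a negative power of $\lambda$. Divide the torus into cells of side $\ell$ centered at $\ell\Z^2$. Their walls run midway between lattice lines. Let $Z_{p,q}$ be the regularized partition function for $2p\times2q$ cells. Then $Z_{p,q}=Z_{q,p}=\tr t_q^p$, where $t_q\geq0$ is the transfer operator of two columns. Every positive trace-class operator satisfies $(\tr t^2/\tr t)^p\leq\tr t^p\leq(\tr t)^p$. Using this in both directions gives
\[
Z_{p,q}\geq\Big(\frac{Z_{2,q}}{Z_{1,q}}\Big)^p\geq\zeta^{4pq}\ ,\qquad\text{where}\quad\zeta^4=\frac{Z_{2,2}}{Z_{1,2}Z_{1,1}}\ .
\]
By~\eqref{eq:smalltorus} with $n=0$, the number $\zeta$ tends to a positive limit $\zeta_0$ when first $N\to\infty$ and then $\ell\to0$. Each of our tori consists of $2p\times2q$ cells once $\ell$ is small. So $G_T(1)>0$, which completes (ii).

\emph{Upper bound.} Write the regularized observable as a product $\prod_BF_B$ over cells, where $F_B$ includes the interaction in $B$. Let $Z(F)$ be the expectation with reflected copies of $F$ in all cells. Apply H\"older's inequality for Schatten norms first to the columns and then to the rows. This gives the chessboard estimate
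\[
\Big|\Big\langle\prod_BF_B\Big\rangle_T\Big|\leq\prod_BZ(F_B)^{1/(4pq)}\ .
\]
Cells without insertions have $Z(F_B)=Z_{p,q}$. For the others, $Z(F_B)\leq\|F_B\|_B^{4pq}$ by Lemma~\ref{lem:box}(iii). Hence
\begin{equation}\label{eq:chessboard}
\frac{|\langle\prod_BF_B\rangle_T|}{Z_{p,q}}\leq\prod_{B\text{ with insertions}}\frac{\|F_B\|_B}{\zeta}\ .
\end{equation}
Each $\|F_B\|_B^4$ is a regularized correlation function on the torus of side $2\ell$. It converges as $N\to\infty$ and does not depend on $T$. Choosing $\ell$ so small that the $y_i$ are centers of cells gives the uniform bound in (iii). There are countably many configurations of points and basis fields, so a diagonal argument gives $S_\infty$.

\emph{Short distances.} Put $m=\prod_iv_i(y_i)$ and $\ell=\lambda^{-k}$. Let $B_r$ be the square of side $\lambda^r$ centered at $0$, with $r$ so large that it contains the $y_i$. Apply~\eqref{eq:chessboard} with cells of side $\lambda^r\ell$. In the central cell, insert the observable
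\[
\prod_i\omega_{i,k}^{-1}\,[v_i]_N(\ell y_i)-\langle m\rangle_\C\ .
\]
Let $N\to\infty$ and then $k\to\infty$. The fourth power of the box norm is a sum of sixteen correlation functions, and~\eqref{eq:smalltorus} applies to each of them. We obtain
\[
\limsup_{k\to\infty}\ \sup_T\Big|\prod_i\omega_{i,k}^{-1}\,S_T\Big(\prod_iv_i(\ell y_i)\Big)-\langle m\rangle_\C\Big|\leq\zeta_0^{-1}\big\|m-\langle m\rangle_\C\big\|_{B_r}\ .
\]
The right side refers to the undeformed CFT. By (C2) and (C3), it is at most
\[
C\sum_{\Delta>0}(C\lambda^{-r})^\Delta\|P_\Delta\Psi(m)\|\ .
\]
By Theorem~\ref{thm:bound}(ii), applied to a dilate of $m$, this tends to zero as $r\to\infty$. This proves (iv).
\end{proof}

\begin{example}[\bf The non-abelian Thirring model]
Consider the field $\phi$ of Example~\ref{ex:wzw}. The $\mathfrak g$-invariant fields of the vacuum sector, for the diagonal action, are closed under operator products. The construction of $u_N$ never leaves this subspace, whose intersection with $\cS$ is spanned by $\one$ and $\phi$. So the only counterterms are the coupling and the vacuum energy.

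For $\mathfrak{su}(2)$ at any level, the primary fields of spin $(\frac12,\frac12)$ split into a singlet with $\kappa=3/4$ and a triplet with $\kappa=-1/4$. Their two-point functions acquire the factors $(\log(1/\ell))^{-3/2}$ and $(\log(1/\ell))^{1/2}$. These are the exponents found in~\cite{AGSZ} for the opposite sign of the coupling, where they appear at long distances.
\end{example}

\section{Summary and Outlook}

We have constructed the ultraviolet limit of marginally relevant deformations for a general class of two-dimensional CFTs, and determined its behavior at short distances. The CFT enters only through its operator product expansion and the Hilbert-Schmidt norms of its transfer operators. Modular invariance lets us use these norms in two directions, and this replaces the Gaussian estimates of earlier constructions.

Two groups of questions remain. The first concerns the passage to Minkowski space. It requires extending $S_\infty$ to a Euclidean invariant family of distributions. The second concerns long distances. The deformed WZW models are expected to be massive, whereas~\eqref{eq:chessboard} gives bounds but no decay. A more accessible infrared problem may be the flow between neighboring minimal models. It would require a version of Theorem~\ref{thm:bound} that is uniform along the minimal series.

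\appendix

\section{Rational CFTs\label{app:rational}}

We use two known results.
\begin{enumerate}[(a)]
\item \cite{Huang,HK2} For a conformal full field algebra over $V\otimes V$, the traces of~\eqref{eq:W} converge absolutely when the real parts of the points are distinct. They extend to doubly periodic, real analytic functions of distinct points. These functions are finite sums of products of chiral and antichiral genus-one conformal blocks. They obey the operator product expansion for two neighboring fields.
\item \cite[Section 13]{GuiSewing} Let $V$ be $C_2$-cofinite, and consider a conformal block with finitely generated modules. The series obtained by sewing it along several pairs of points converges absolutely and locally uniformly. This holds for arbitrary analytic coordinates, as long as the sewing discs are disjoint and avoid the other marked points.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:rational}]
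Invariance of the scalar product expresses the adjoint of $Y(v,z)$ through the change of coordinate $z\mapsto1/\bar z$. On the cylinder this is the reflection $x\mapsto-\bar x$, which gives the formula for $W(m)^*$.

Following~\cite{KS}, $\|W(m)\|_\HS^2$ is then the trace for $m$ times its mirror image, and it is finite by (a). For the same reason, $\|W(m)-W(m')\|_\HS^2$ is continuous in the positions. So $W$ extends to points with equal real parts, and the product and trace formulas extend with it. Invariance under the quarter turn is the assumed modular invariance. This proves (C1).

In the plane, (C2) is part of the definition of a full field algebra. On the torus, the series in (C2) is obtained by sewing a sphere to the torus in each chirality. By (b), it converges to a real analytic function of the positions. When the distances of the points of $m$ from $y$ are strongly ordered, it equals the iterated two-field expansion, and hence $\langle mm'\rangle_T$ by (a). The identity extends by analyticity.

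By (a), it suffices to prove (C3) for a single chiral block $\psi$ on unitary modules $M_1,\dots,M_4$. Its complex conjugate is a block on the conjugate torus, for the contragredient modules. Add one vacuum insertion to each torus, and sew the two along the four pairs of points with a small parameter $t>0$. Up to a fixed power of $t$, the resulting series is
\[
\sum_{n_1,\dots,n_4\geq0}t^{n_1+\dots+n_4}\big\|\psi|_{M_1(n_1)\otimes\cdots\otimes M_4(n_4)}\big\|^2\ ,
\]
where $M(n)$ is the $n$-th level of $M$. It converges by (b). The norms therefore grow at most exponentially in the levels, which gives (C3).
\end{proof}

\section{Two lemmas on difference equations\label{app:difference}}

Let $\cE=\cE_c\oplus\cE_h$ be a Banach space with $\dim\cE_c<\infty$, and let $\cL$ be a bounded operator preserving both summands. Assume that $\cL=1$ on $\cE_c$, and that the spectrum of $\cL$ on $\cE_h$ avoids the unit circle. For sequences indexed by $j\geq j_0$, put
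\[
\|x\|_\alpha=\sup_j\big(j^\alpha\|x_j^c\|+j^{\alpha+1/2}\|x_j^h\|\big)\ ,\qquad\|f\|_\alpha'=\sup_j\big(j^{\alpha+1}\|f_j^c\|+j^{\alpha+1/2}\|f_j^h\|\big)\ .
\]

\begin{lemma}\label{lem:slow}
Let $M$ be a bounded operator whose compression $M_c$ to $\cE_c$ is diagonalizable with real eigenvalues. Let $\alpha\in\mathbb R$ not be one of them. For large $j_0$, there is a linear map $f\mapsto x$ that solves
\[
x_{j-1}=(\cL+M/j)x_j+f_j\qquad(j>j_0)
\]
and satisfies $\|x\|_\alpha\leq C\|f\|_\alpha'$, with $C$ independent of $j_0$.
\end{lemma}
\begin{proof}
First drop all blocks of $M$ except $M_c$. On the contracting part of $\cE_h$, put $x_j=\sum_{i>j}\cL^{i-j-1}f_i$. On the expanding part, put $x_j=-\sum_{j_0<i\leq j}\cL^{i-j-1}f_i$. The kernels decay exponentially, so they preserve power weights.

On the eigenspace of $M_c$ with eigenvalue $\kappa$, let $\pi_j=\prod_{j_0<i\leq j}(1+\kappa/i)$, which is comparable to $(j/j_0)^\kappa$. Put
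\[
x_j=\pi_j^{-1}\sum_{i>j}\pi_{i-1}f_i\quad\text{if }\kappa<\alpha\ ,\qquad x_j=-\pi_j^{-1}\sum_{j_0<i\leq j}\pi_{i-1}f_i\quad\text{if }\kappa>\alpha\ .
\]
Both expressions are $O(j^{-\alpha})\|f\|'_\alpha$. The dropped blocks of $M/j$ have norm $O(j_0^{-1/2})$ as a map from $\|\cdot\|_\alpha$ to $\|\cdot\|'_\alpha$. A Neumann series restores them.
\end{proof}

For the second lemma, let $\cL$ preserve a splitting $\cE=\cE_1\oplus\cE_2$. Assume that $\cL^{-1}$ exists and is power bounded on $\cE_1$, and that the spectral radius of $\cL$ on $\cE_2$ is less than some $\vartheta<1$.

\begin{lemma}\label{lem:shadow}
For every $C'$ there are $\delta,C>0$, independent of $j_0$ and $N$, with the following property. Let $h:\cE_1\to\cE_2$ and $r_j:\cE\to\cE$ have Lipschitz constants $C'$ and $\delta$ on the balls of radius $C\beta$. Suppose that $\|h(0)\|\leq\beta$ and $\|r_j(0)\|\leq\beta\vartheta^{N-j}$. Then the problem
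\[
d_{j-1}=\cL d_j+r_j(d_j)\quad(j_0<j\leq N)\ ,\qquad d_{j_0}^{(1)}=0\ ,\qquad d_N^{(2)}=h(d_N^{(1)})
\]
has a unique solution with $\|d_j\|\leq C\beta\vartheta^{N-j}$.
\end{lemma}
\begin{proof}
The problem is equivalent to
\begin{align}
d_j^{(1)}&=-\sum_{j_0<i\leq j}\cL^{i-j-1}r_i^{(1)}(d_i)\ ,\label{eq:shadow1}\\
d_j^{(2)}&=\cL^{N-j}h(d_N^{(1)})+\sum_{j<i\leq N}\cL^{i-j-1}r_i^{(2)}(d_i)\ .\nonumber
\end{align}
Substitute~\eqref{eq:shadow1} for the argument of $h$, and use the norm $\max_j\vartheta^{j-N}\|d_j\|$. Both sums are geometric. The right sides therefore define a map that sends $0$ to an element of norm $O(\beta)$ and has Lipschitz constant $O(\delta)$. For large $C$ and small $\delta$, it is a contraction of the ball of radius $C\beta$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AMT} M.~S. Adamo, Y.~Moriwaki and Y.~Tanimoto, Osterwalder-Schrader axioms for unitary full vertex operator algebras, arXiv:2407.18222.
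\bibitem{ABKM} S.~Adams, S.~Buchholz, R.~Koteck\'y and S.~M\"uller, Cauchy-Born rule from microscopic models with non-convex potentials, arXiv:1910.13564.
\bibitem{AGSZ} I.~Affleck, D.~Gepner, H.~J. Schulz and T.~Ziman, J. Phys. A 22 (1989) 511.
\bibitem{Arora} S.~Arora, J. ACM 45 (1998) 753.
\bibitem{BBS} R.~Bauerschmidt, D.~Brydges and G.~Slade, Structural stability of a dynamical system near a non-hyperbolic fixed point, Ann. Henri Poincar\'e 16 (2015) 1033.
\bibitem{Bh} D.~Bhattacharya, The marginal sine-Gordon field theory, arXiv:2611.29024.
\bibitem{BY} D.~Brydges and H.-T. Yau, Commun. Math. Phys. 129 (1990) 351.
\bibitem{Cardy} J.~L. Cardy, Logarithmic corrections to finite-size scaling in strips, J. Phys. A 19 (1986) L1093.
\bibitem{CF} F.~Constantinescu and R.~Flume, Phys. Lett. B 326 (1994) 101.
\bibitem{DF} R.~Dashen and Y.~Frishman, Phys. Lett. B 46 (1973) 439.
\bibitem{DR} M.~Disertori and V.~Rivasseau, Ann. Henri Poincar\'e 1 (2000) 1.
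\bibitem{Duch} P.~Duch, Construction of Gross-Neveu model using Polchinski flow equation, arXiv:2403.18562.
\bibitem{FMRS} J.~Feldman, J.~Magnen, V.~Rivasseau and R.~S\'en\'eor, Commun. Math. Phys. 103 (1986) 67.
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb and B.~Simon, Commun. Math. Phys. 62 (1978) 1.
\bibitem{GK} K.~Gaw\c{e}dzki and A.~Kupiainen, Commun. Math. Phys. 102 (1985) 1.
\bibitem{GW} R.~Goodman and N.~Wallach, J. Funct. Anal. 63 (1985) 299.
\bibitem{Gowers} W.~T. Gowers, Geom. Funct. Anal. 11 (2001) 465.
\bibitem{GuiUnitary} B.~Gui, Unitarity of the modular tensor categories associated to unitary vertex operator algebras, II, arXiv:1712.04931.
\bibitem{GuiSewing} B.~Gui, Convergence of sewing conformal blocks, arXiv:2011.07450.
\bibitem{Huang} Y.-Z. Huang, Differential equations, duality and modular invariance, Commun. Contemp. Math. 7 (2005) 649.
\bibitem{HK1} Y.-Z. Huang and L.~Kong, Full field algebras, arXiv:math/0511328.
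\bibitem{HK2} Y.-Z. Huang and L.~Kong, Modular invariance for conformal full field algebras, arXiv:math/0609570.
\bibitem{KS} R.~K\"onig and V.~B. Scholz, Matrix product approximations to conformal field theories, arXiv:1509.07414.
\bibitem{Kutasov} D.~Kutasov, Phys. Lett. B 227 (1989) 68.
\bibitem{LV} R.~Li and B.~Vicedo, Effective Hamiltonians and Wilson-Polchinski renormalisation, arXiv:2602.19880.
\bibitem{OpenAI} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint (2026), github.com/openai/math.
\bibitem{Sfetsos} K.~Sfetsos, Nucl. Phys. B 880 (2014) 225.
\bibitem{Tener} J.~E. Tener, Fusion and positivity in chiral conformal field theory, arXiv:1910.08257.
\end{thebibliography}

\end{document}
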